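\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title[Kernels with convex level sets]{Regularity for integro-differential equations\\ whose kernels have convex level sets}
\author{Claude}
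\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider fully nonlinear elliptic and parabolic integro-differential equations whose measurable kernels are comparable to an arbitrary even kernel with convex level sets. We prove a H\"older estimate, in a geometry read off from the level sets, with an exponent and a constant that depend only on the dimension and the ellipticity constants. No order, homogeneity, isotropy or doubling is assumed. A degenerate second order part is allowed, and the level sets may vary slowly from point to point.

\bigskip

\noindent{\sc AMS Subject Classification MSC 2020}: 35R09, 35K55, 47G20, 35D40, 35B65
\end{abstract}

\maketitle

\section{Introduction}

We study the interior regularity of solutions of
\begin{equation}\label{eq}
u_t-\inf_\alpha\sup_\beta L_{\alpha\beta}u=f,
\end{equation}
and of its stationary version, where
$$
L_{\alpha\beta}u(t,x)=\int_{\R^n}\big(u(t,x+y)+u(t,x-y)-2u(t,x)\big)K_{\alpha\beta}(t,x,y)\,dy .
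$$
The kernels are even in $y$, merely measurable, and satisfy
\begin{equation}\label{bounds}
\lambda K(y)\le K_{\alpha\beta}(t,x,y)\le \Lambda K(y).
\end{equation}
Of the reference kernel $K$ we ask only that it is even and that
\begin{equation}\label{convex}
0<\int_{\R^n}\min\{1,|y|^2\}K(y)\,dy<\infty,\qquad \{K>s\}\ \text{is convex for every } s>0 .
\end{equation}

Such equations describe stochastic games driven by jumps. A basic question is for which $K$ the bounds \eqref{bounds} alone force solutions to be regular, as uniform ellipticity does in the theorem of Krylov and Safonov \cite{KS}. For $K=(2-\sigma)|y|^{-n-\sigma}$, H\"older estimates go back to \cite{BL,S}. Estimates that are uniform as $\sigma\to2$ are due to Caffarelli and Silvestre \cite{CS}; see \cite{CD,SS} for the parabolic case. Other radial kernels are treated under a lower bound on the order in \cite{G,KKL,KL,Ki}. Kernels of order zero \cite{KM} and truncated kernels \cite{KSS} have been treated by methods that degenerate near order two. Very general jumps are allowed in \cite{Mou,CM}, but in the presence of a uniformly elliptic second order part.

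The closest work is that of Caffarelli, Leit\~ao and Urbano \cite{CLU}, who took
\begin{equation}\label{CLUkernel}
K(y)=\frac{c_\sigma}{\sum_{i=1}^n|y_i|^{n+\sigma_i}}
\end{equation}
and found that the right geometry for the problem is that of the level sets of $K$. Their approach was continued in \cite{dSL,CTU}. In these papers the level sets are generated by a group of dilations or by a Monge--Amp\`ere equation, and the proofs depend on that structure.

We show that convexity of the level sets is enough. For $0<\tau<\int K$, let $\Theta_\tau$ be the closure of the level set $\{K>s\}$ for which $\int\min\{K,s\}=\tau$, and put $\Theta_\tau=\{0\}$ for all larger $\tau$. Let $h_\tau$ be the support function of $\Theta_\tau$, and let $E_\tau$ be the convex set with support function
$$
\Big(\frac1\tau\int_0^\infty h_{\max\{s,\tau\}}(\xi)^2\,ds\Big)^{1/2}.
$$
Roughly, $\Theta_\tau$ is the shape of the jumps that occur at rate $\tau$, and $E_\tau$ is the region explored in time $1/\tau$. If $u$ is bounded and solves \eqref{eq} in the cylinder $\cC_{\tau_0}$, where $\cC_\tau=(-1/\tau,0]\times\inte E_\tau$, we prove that
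\begin{equation}\label{main}
\osc_{\cC_\tau}u\le C\Big(\frac{\tau_0}{\tau}\Big)^{\gamma}\Big(\sup|u|+\frac{\sup|f|}{\tau_0}\Big)\qquad\text{for all }\tau\ge\tau_0,
\end{equation}
\emph{where $\gamma>0$ and $C$ depend only on $n$, $\lambda$ and $\Lambda$}. The estimate is invariant under linear changes of variables, and the sets $E_\tau$ cannot be essentially enlarged (Remark \ref{optimal}).

The full statement, Theorem \ref{holder}, is more general in three ways. The upper bound in \eqref{bounds} is needed only in an integrated form. The operators may have a degenerate second order part and jumps confined to subspaces. Finally, the level sets may depend on $(t,x)$, provided they vary slowly in their own geometry. This last point addresses the spatial changes of the exponents $\sigma_i$ that were left open in \cite{CLU}; see Corollary \ref{variable}.

For the fractional Laplacian with $\sigma$ near $2$, the sets $\Theta_\tau$ and $E_\tau$ are balls whose radii have ratio about $\sqrt{2-\sigma}$. In general $\Theta_\tau$ may be as large as $E_\tau$ in some directions and far smaller in the others, at $n$ unrelated scales. The equation then behaves like one of order zero and like one of order two at the same time. This raises three difficulties.

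\begin{enumerate}
\medskip
\item \textit{The ABP estimate.} In \cite{CS,CLU} one finds, at each contact point, a single level set on most of which the solution is close to its tangent plane. Here the diffusion in different directions may be produced by jumps of unrelated sizes, and no single level set detects it. Integral ABP estimates are not available either \cite{JX}. We use instead a discrete form of the convex test functions of Krylov \cite[\S2.2]{Kr}, in the spirit of \cite{KT,ABP}. After convolution with an exponential, the Hessian of such a function is almost constant along all small jumps, whatever their shape, and all other jumps have the good sign.

\medskip
\item \textit{The covering argument.} There are no dilations, the sets $E_\tau$ need not be doubling, and positivity need not spread in the directions of order zero. We run the Calder\'on--Zygmund argument on the right-hand sides of barriers, as is done for Green functions in \cite{E,FS}, and stop it at the size of the jumps. We then argue by induction on the dimension, from the shortest axis of $\Theta_\tau$ to the longest. The outcome, Theorem \ref{boxes}, is a Krylov--Safonov lemma for unions of boxes of arbitrary eccentricity. It is the main new step.

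\medskip
\item \textit{Arbitrary sets.} To pass from unions of boxes to arbitrary sets we use one last jump, as in \cite{BL,S}. A single level set carries no mass, so we average our barriers over the rates between $\tau$ and $2\tau$. This plays the role of the intrinsic scaling of \cite{KM}.
\end{enumerate}
\medskip

Since the constants do not depend on $K$, all limits are covered at once: order two, order zero, integrable kernels, and different limits in different directions. The H\"older estimate of Krylov and Safonov is a special case, and the proof does not use it. We do not prove a Harnack inequality, which is false in this generality even for radial kernels \cite{MM}. Nor do we treat non-symmetric kernels, lower bounds that hold only in measure \cite{SS}, or the measurable variable orders allowed for radial kernels in \cite{Ki}.

Section \ref{prelim} introduces the class of operators and its geometry. Section \ref{abp} contains the substitute for the ABP estimate, and Section \ref{barriers} the barriers and the covering argument. In Section \ref{regularity} we prove a growth lemma, the estimate \eqref{main} and its consequences.

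\section{Extremal operators and viscosity solutions}\label{prelim}

Write $\delta(\phi,x,y)=\phi(x+y)+\phi(x-y)-2\phi(x)$. An \emph{operator} is a pair $L=(a,\nu)$, where $a$ is a non-negative symmetric matrix and $\nu$ is a symmetric measure on $\R^n\setminus\{0\}$ that integrates $\min\{1,|y|^2\}$. We set
\begin{gather*}
L\phi(x)=\tr\big(aD^2\phi(x)\big)+\int\delta(\phi,x,y)\,\nu(dy),\\
\Psi_L(\xi)=\xi\cdot a\xi+\int\min\{1,(\xi\cdot y)^2\}\,\nu(dy),
\end{gather*}
and we write $(a,\nu)\succeq(a',\nu')$ if $a\ge a'$ and $\nu\ge\nu'$.

For a compact convex set $\Theta=-\Theta$, let $U_\Theta$ be the uniform probability measure on $\Theta$, taken in its linear span. By John's theorem there is an ellipsoid $\mathcal E$ in that span with $\mathcal E\subset\Theta\subset\sqrt n\,\mathcal E$. Hence the support function $h$ of $\Theta$ satisfies
\begin{equation}\label{john}
c_n\,h(\xi)^2\le\int(\xi\cdot y)^2\,U_\Theta(dy)\le h(\xi)^2,\qquad 0<c_n\le1 .
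\end{equation}

\begin{definition}
A \emph{profile} consists of a non-negative symmetric matrix $A$ and a non-increasing family $(\Theta_s)_{s>0}$ of compact convex sets $\Theta_s=-\Theta_s$ with $\int_1^\infty(\diam\Theta_s)^2ds<\infty$. Its \emph{reference operator} is $L_0=(A,\mu)$, where
$$
\mu=\int_0^\infty U_{\Theta_s}\,ds\qquad\text{on }\R^n\setminus\{0\}.
$$
Given $0<\lambda\le1\le\Lambda$, the class $\cL$ consists of all operators $L$ with
$$
L\succeq\lambda L_0\qquad\text{and}\qquad\Psi_L\le\Lambda\Psi_{L_0}.
$$
\end{definition}

\begin{remark}
Every even $K$ satisfying \eqref{convex} defines a profile with $A=0$ and $\mu=K\,dy$. Indeed, for $0<s<\operatorname{ess\,sup}K$ the convex set $\{K>s\}$ has positive finite measure, so it is bounded. The change of variables $\tau=\int\min\{K,s\}$, $d\tau=|\{K>s\}|\,ds$, turns $K=\int_0^\infty\one_{\{K>s\}}\,ds$ into $K\,dy=\int_0^\infty U_{\Theta_\tau}d\tau$. The condition on the diameters follows from \eqref{john} and $\int_{\Theta_1}|y|^2K<\infty$. Operators whose kernels satisfy \eqref{bounds} belong to $\cL$.
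\end{remark}

Let $h_s$ be the support function of $\Theta_s$. We define $E_\tau$ as the compact convex set whose support function is the seminorm $H_\tau$ given by
\begin{equation}\label{H}
\tau H_\tau(\xi)^2=\xi\cdot A\xi+\tau\,h_\tau(\xi)^2+\int_\tau^\infty h_s(\xi)^2\,ds .
\end{equation}

\begin{lemma}\label{geometry}
We have $\Theta_\tau\subset E_\tau$, and $E_{k\tau}\subset k^{-1/2}E_\tau$ for $k\ge1$. If $E_\tau\subset\overline B_b$ and $(a,\nu)\in\cL$, then
\begin{equation}\label{upper}
\tr a+\int\min\{b^2,|y|^2\}\,\nu(dy)\le 2n\Lambda b^2\tau .
\end{equation}
\end{lemma}

\begin{proof}
Clearly $H_\tau\ge h_\tau$. Also $\tau H_\tau^2=\xi\cdot A\xi+\int_0^\infty h^2_{\max\{s,\tau\}}ds$ is non-increasing in $\tau$. If $H_\tau(\xi)\le1$, then
\begin{equation}\label{symbol}
\Psi_{L_0}(\xi)\le\xi\cdot A\xi+\tau+\int_\tau^\infty h_s(\xi)^2ds\le2\tau .
\end{equation}
Taking $\xi=e_i/b$ and summing over $i$ gives \eqref{upper}.
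\end{proof}

These definitions are compatible with the changes of variables $(t,x)\mapsto(ct,Sx)$, for $c>0$ and $S$ invertible. The new profile is $(c^{-1}SAS^*,(S\Theta_{cs})_s)$, the new sets are $SE_{c\tau}$, and $\lambda,\Lambda$ are unchanged.

From now on a profile is given at each point $X=(t,x)$, and we write $A(X)$, $\Theta_s(X)$, $E_\tau(X)$, $\mu_X$, $\cL(X)$. The extremal operators are
$$
M^-\phi(X)=\inf_{L\in\cL(X)}L\phi(X),\qquad M^+\phi(X)=\sup_{L\in\cL(X)}L\phi(X).
$$
The cylinders at $X_0=(t_0,x_0)$ are
$$
\cC_\tau(X_0)=(t_0-1/\tau,t_0]\times\big(x_0+\inte E_\tau(X_0)\big).
$$
They decrease with $\tau$, and may be empty for large $\tau$, as happens for integrable kernels.

\begin{definition}\label{slow}
The profile \emph{varies slowly} at $X_0$, with constants $N\ge1$ and $\tau_0>0$, if for all $\tau\ge\tau_0$ and $X\in\cC_\tau(X_0)$,
\begin{gather*}
N^{-1}\Theta_\tau(X_0)\subset\Theta_\tau(X)\subset N\Theta_\tau(X_0),\\
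N^{-1}E_\tau(X_0)\subset E_\tau(X)\subset NE_\tau(X_0).
\end{gather*}
\end{definition}

A profile that does not depend on $X$ varies slowly with $N=1$ and any $\tau_0$.

\begin{definition}
Let $u$ be bounded in a time slab and continuous in a cylinder $\cC$ contained in it. We say that $M^-u-u_t\le C_0$ in $\cC$ in the viscosity sense if $M^-\phi(X)-\phi_t(X)\le C_0$ whenever $X=(t,x)\in\cC$ and $\phi$ is a bounded $C^2$ function on some $(t-\epsilon,t]\times\R^n$ with $\phi\le u$ there and $\phi(X)=u(X)$. The inequality $M^+u-u_t\ge-C_0$ is defined in the same way, with $\phi\ge u$.
\end{definition}

Viscosity solutions of \eqref{eq}, or of its stationary version, in the usual sense of \cite{CS,CD} satisfy both inequalities with $C_0=\sup|f|$.

\section{An ABP estimate at finite resolution}\label{abp}

This section and the next concern operators on $\R^m$, and make no reference to profiles. We call $L=(a,\nu)$ \emph{normalized} if
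$$
V(L):=a+\int y\otimes y\,\nu(dy)\qquad\text{satisfies}\qquad\tr V(L)\le1 .
$$

\begin{definition}
For $0<\beta\le1$ and $\ell>0$, the class $\cG(\beta,\ell)$ consists of the normalized operators $L$ for which there is $L_1=(a_1,\nu_1)\preceq L$ with
$$
\supp\nu_1\subset\overline B_\ell,\qquad V(L_1)\ge\beta I,\qquad\int|y|^4\,\nu_1(dy)\le\beta\ell^2 .
$$
\end{definition}

The class increases with $\ell$. The rescaling $(t,x)\mapsto(t/r^2,x/r)$ preserves normalized operators and takes $\cG(\beta,\ell)$ to $\cG(\beta,\ell/r)$.

A \emph{cube} of side $r$ is a translate $Q$ of $(0,r^2]\times[0,r)^m$, and we put $Q^+=Q+(2r^2,0)$. Each cube splits into $2^{m+2}$ cubes of half its side, and \emph{dyadic cubes} are obtained from a grid of unit cubes in this way.

The next lemma is a discrete version of Krylov's construction \cite[\S2.2]{Kr}.

\begin{lemma}\label{convexfn}
Let $G$ be a non-empty union of dyadic cubes of side $\varrho$ inside a unit cube, and let $\omega=|G|^{1/(m+1)}$. There is a function $z(t,x)$ on $\R\times\R^m$, convex in $x$ and non-increasing in $t$, such that $-C\omega\le z\le\omega|x|$ and the following holds. If one of the cubes of $G$ has time interval $I$ and spatial centre $\bar x$, the non-negative measure $\Delta z-z_t$ gives mass at least $c\varrho^{m+2}$ to $\overline I\times\overline B_{2\varrho}(\bar x)$. Here $C,c>0$ depend only on $m$.
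\end{lemma}

\begin{proof}
Let the unit cube have time interval $(0,1]$. For $1\le k\le\bar k:=\varrho^{-2}$, let $Y_k$ be the set of spatial centres of the cubes of $G$ with time interval $I_k=((k-1)\varrho^2,k\varrho^2]$. Put $z_0=\omega|x|$. Given $z_{k-1}$, let $z_k$ be the supremum of all convex functions $v\le z_{k-1}$ on $\R^m$ such that
\begin{equation}\label{discrete}
z_{k-1}(x)-v(x)+\sum_{i=1}^m\delta(v,x,\varrho e_i)\ge\varrho^2\qquad\text{for }x\in Y_k .
\end{equation}
The function $z_{k-1}-\varrho^2$ is one of these. Since the left side of \eqref{discrete} increases with the values of $v$ away from $x$, the supremum $z_k$ also satisfies \eqref{discrete}.

Let $z_k^*$ be the Legendre transform. For almost every $p\in B_\omega$, the coercive function $z_k(y)-p\cdot y$ has a unique minimum point $x$, and
$$
z_k^*(p)-z_{k-1}^*(p)\le z_{k-1}(x)-z_k(x).
$$
Suppose that the right side is positive. Then $x\in Y_k$ and \eqref{discrete} is an equality at $x$. Otherwise $\max\{z_k(y),\,z_k(x)+p\cdot(y-x)+\epsilon\}$, which differs from $z_k$ only near $x$, would be admissible for small $\epsilon>0$. At a point of equality every term in \eqref{discrete} lies in $[0,\varrho^2]$. So $z_{k-1}(x)-z_k(x)\le\varrho^2$, and the subdifferential of $z_k$ at $x$ lies in a Euclidean cube of side $\varrho$. Therefore
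$$
\int_{B_\omega}(z_k^*-z_{k-1}^*)\,dp\le\varrho^{m+2}\,\#Y_k .
$$
As $z_0^*=0$ in $B_\omega$, summing over $k$ and using Jensen's inequality gives
$$
-\min z_{\bar k}=z_{\bar k}^*(0)\le|G|/|B_\omega|=C\omega .
$$
Define $z=z_k$ for $t\in I_k$, $z=z_0$ for $t\le0$, and $z=z_{\bar k}$ for $t>1$.

It remains to estimate the mass. Let $\bar x\in Y_k$, and rescale so that $\varrho=1$ and $\bar x=0$. Let $v\ge0$ be $z_k$ minus a supporting affine function at $0$, and let $d=\sup_{B_1}v$. By \eqref{discrete} and Jensen's inequality for $z_{k-1}$,
$$
\frac1{|B_1|}\int_{B_1}(z_{k-1}-z_k)+(2m+1)\,d\ge1 .
$$
Convexity gives $d\le C\int_{B_2}v$ and $v(y)\le y\cdot\nabla v(y)$. By the divergence theorem on each ball $B_r$, $r<2$, it follows that $d\le C\,\Delta z_k(B_2)$. Finally, the mass in question is at least $\int_{B_1}(z_{k-1}-z_k)+\Delta z_k(B_2)$.
\end{proof}

Our ABP estimate takes the dual form of a small subsolution.

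\begin{theorem}\label{ABPthm}
Let $G$ be a union of dyadic cubes of side $\varrho\ge\ell$ inside a unit cube. There is a smooth function $\psi$ on $\R\times\R^m$ such that
$$
|\psi|\le C|G|^{\frac1{m+1}}(1+|x|),\qquad L\psi-\psi_t\ge\one_G\quad\text{for all }L\in\cG(\beta,\ell),
$$
where $C$ depends only on $m$ and $\beta$.
\end{theorem}

\begin{proof}
We may assume that $G$ is not empty. Fix $0\le\eta_0\in C_c^\infty(\R)$ with $\eta_0=1$ on $[-1,1]$, and put
$$
\eta(t,x)=\varrho^{-m-2}\,\eta_0(t/\varrho^2)\exp\big(-\sqrt{1+|x|^2/\varrho^2}\,\big),\qquad\psi=\eta*z .
$$
Then $\psi$ has the stated size, is convex in $x$, and satisfies $\psi_t\le0$. By Lemma \ref{convexfn}, $\Delta\psi-\psi_t\ge c\one_G$.

For $|y|\le\varrho$ we have $\eta(t,x+y)\ge e^{-1}\eta(t,x)$. Since $D^2z$ is a measure with values in the non-negative matrices, this gives $D^2\psi(t,x+y)\ge e^{-1}D^2\psi(t,x)$. Hence $\delta(\psi,x,y)\ge e^{-1}\,y\cdot D^2\psi(t,x)y$ for $|y|\le\varrho$. By convexity,
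$$
L\psi\ge L_1\psi\ge e^{-1}\tr\big(V(L_1)D^2\psi\big)\ge e^{-1}\beta\,\Delta\psi .
$$
So a multiple of $\psi$ has the required properties.
\end{proof}

\section{Barrier functions}\label{barriers}

Let $\cF$ be a non-empty family of normalized operators on $\R^m$, and put
$$
Pw=\inf_{L\in\cF}Lw-w_t .
$$
We allow $m=0$, in which case $Pw=-w_t$. The operator $P$ is superadditive and positively homogeneous, and $P(-|x|^2)\ge-2$. If $F\in C^2(\R)$ is convex and non-decreasing, then $PF(w)\ge F'(w)Pw$. We fix one such $F$ with
$$
F=0\ \text{ on }(-\infty,1/4],\qquad F(1/2)\ge1,\qquad F'\le8 .
$$

\begin{definition}
A function $g\ge0$ \emph{reaches} a set $Z\subset\R\times\R^m$ if there is a non-negative $\Phi\in C_c^2(\R\times\R^m)$, called a \emph{barrier}, such that $P\Phi\ge-g$ everywhere and $\Phi\ge1$ on $Z$.
\end{definition}

If $\chi(t)\ge0$ is non-increasing and $\Phi\ge0$, then
\begin{equation}\label{cutoff}
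P(\chi\Phi)=\chi P\Phi-\chi'\Phi\ge\chi P\Phi .
\end{equation}
So it is enough to construct a barrier up to some time later than $Z$, and then to cut it off. Under the rescaling $(t,x)\mapsto(t/r^2,x/r)$, the function $g$ is multiplied by $r^2$.

The first lemma allows us to compose barriers.

\begin{lemma}\label{relay}
Let $Z_1,\dots,Z_J$ lie in time slabs of lengths $T_1,\dots,T_J$, and suppose that $g_i/T_i$ reaches $Z_i$. If $b\sum_i\one_{Z_i}$ reaches $Z$, then $2b\sum_ig_i$ reaches $Z$.
\end{lemma}

\begin{proof}
Let $\Phi_i$ and $\Phi$ be the barriers. Choose smooth non-increasing functions $0\le\chi_i\le2$ with $\chi_i'\le-1/T_i$ on the $i$-th slab. By \eqref{cutoff}, $P(T_i\chi_i\Phi_i)\ge\one_{Z_i}-2g_i$. Then $\Phi+b\sum_iT_i\chi_i\Phi_i$ is the required barrier.
\end{proof}

The second lemma adds variables in which no ellipticity is assumed. Write $x=(x',x'')$, where either group may be empty. On functions of $x''$, an operator $L$ acts as an operator $L''$, its \emph{projection}. This is normalized if $L$ is.

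\begin{lemma}\label{localize}
Let $Q=(0,r^2]\times[0,r)^m$, and let $Q''$ be its projection on the variables $(t,x'')$. Let $Y$ be a set of points $(t,x'')$ with $0<t\le r^2$, and let $b\ge1$. Suppose that $br^{-2}\one_Y$ reaches $(Q'')^+$ for the projections of the operators in $\cF$. Then
$$
8b\,r^{-2}\,\one_Y(t,x'')\,\one_{\{|x|\le\Gamma r\}}
$$
reaches $Q^+$ for $\cF$, where $\Gamma=\Gamma(m,b)$. The barrier can be taken to be at most $8b$ and supported in $[0,4r^2]\times\overline B_{\Gamma r}$.
\end{lemma}

\begin{proof}
Take $r=1$, and let $\Phi(t,x'')$ be the given barrier. At a maximum point of $\Phi(t,\cdot)$ we have $L''\Phi\le0$, hence $\Phi_t\le b\one_Y$. It follows that $\Phi\le b\min\{t^+,1\}$. For $t\ge0$ put
$$
w=\Phi(t,x'')-\epsilon\,(|x|^2+2t),\qquad\epsilon=(4m+24)^{-1}.
$$
Then $Pw\ge-b\one_Y$, and $w\ge3/4$ on $Q^+$. The function $F(w)$ is at most $8b$. It vanishes near $t=0$ and for $|x|\ge\Gamma:=\sqrt{b/\epsilon}$. Extend it by zero to $t<0$ and cut it off between $t=3$ and $t=4$.
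\end{proof}

In the next three lemmas $m\ge1$ and $\cF\subset\cG(\beta,\ell)$. Constants depend only on $m$, $\beta$ and the parameters indicated.

\begin{lemma}\label{spread}
If $\ell\le1$ and $T\ge1$, then $C_T\one_{(0,1]\times B_1}$ reaches $[1,T]\times B_T$.
\end{lemma}

\begin{proof}
Put $M=T^2+2$ and $w=Mt-|x|^2$, so that $w\le W:=M(T+1)$ for $t\le T+1$. Let $p\ge3$ and $\varphi(s)=(s^+)^p$. The two increments $w(x\pm y)-w(x)$ have sum $-2|y|^2$, and the larger one is $2|x\cdot y|-|y|^2$. Since $\varphi''$ is non-negative and non-decreasing,
$$
\delta(\varphi(w),x,y)\ge-2|y|^2\varphi'(w)+\tfrac12\varphi''(w)\big((2|x\cdot y|-|y|^2)^+\big)^2 .
$$
The last square is at least $2(x\cdot y)^2-|y|^4$. We keep the terms with $\varphi''$ only for the part $L_1$ of $L$, and obtain
$$
L\varphi(w)\ge-2\varphi'(w)+\beta\,\varphi''(w)\big(|x|^2-\tfrac12\ell^2\big)^+ .
$$
Let $\Phi=e^{-bt}\varphi(w)$. Where $w\le0$ we have $P\Phi\ge0$. Where $w>0$,
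$$
e^{bt}P\Phi\ge bw^p-(M+2)p\,w^{p-1}+\tfrac12\beta\,p(p-1)\,w^{p-2}\one_{\{|x|\ge1\}} .
$$
Choose $p$ with $\beta(p-1)\ge2(M+2)W$, and then $b=(M+2)p$. For $t\le T+1$ the right side is non-negative if $|x|\ge1$ or $w\ge1$. The remaining points have $|x|<1$ and $0<t<2/M$, and there $P\Phi\ge-b$. On $[1,T]\times B_T$ we have $\Phi\ge e^{-bT}$.
\end{proof}

\begin{lemma}\label{dense}
There is $\varepsilon_0\in(0,1)$ with the following property. Let $S$ be a union of dyadic cubes of side $\varrho\ge16\ell$. Let $Q$ be a dyadic cube of side $r\ge\varrho$, with top time $t_Q$ and spatial centre $x_Q$, such that $|Q\setminus S|\le\varepsilon_0|Q|$. Then, for every $T\ge1$,
$$
C_T\,r^{-2}\one_{S\cap Q}\quad\text{reaches}\quad[t_Q,t_Q+Tr^2]\times B_{Tr}(x_Q).
$$
\end{lemma}

\begin{proof}
Assume that $Q=(0,1]\times[-\frac12,\frac12)^m$, and let $\psi$ be given by Theorem \ref{ABPthm} for $G=Q\setminus S$. If $\varepsilon_0$ is small, then $33|\psi|\le(1+|x|)/16$. The function
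$$
w=t-16|x|^2+33\psi
$$
satisfies $Pw\ge-33\,\one_S$ in $Q$. If $t\le1$ and $w>1/4$, then $t>1/8$ and $|x|<1/4$. Moreover $w\ge1/2$ on $[\frac34,\frac78]\times B_{1/16}$. Cutting off $F(w)$ between $t=7/8$ and $t=1$, we see that $C\one_{S\cap Q}$ reaches this cylinder. Since $\ell\le1/16$, we conclude by Lemma \ref{spread} at scale $1/16$ and Lemma \ref{relay}.
\end{proof}

We now iterate, using the stacked cubes of \cite{KS}; see also \cite{IS}.

\begin{lemma}[Calder\'on--Zygmund]\label{CZ}
Let $S\subset(0,\frac32]\times[0,1)^m$ be a union of dyadic cubes of side $\varrho$, where $16\ell\le\varrho\le1/2$. If $|S|\ge\varsigma>0$, then $C_\varsigma\one_S$ reaches $Z=(2,3]\times[0,1)^m$.
\end{lemma}

\begin{proof}
Choose an integer $k$, then an integer $J$, and then a dyadic number $r_0\le1/2$, such that
$$
q:=\frac{k}{(k+1)(1-\varepsilon_0)}>1,\qquad\varsigma q^J>2,\qquad(k+1)Jr_0^2\le\frac14 .
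$$
Starting from $S_0=S$, we construct sets $S_j$ that are unions of dyadic cubes of side $\varrho$. Call a dyadic cube $Q$ \emph{dense} for $S_j$ if $|Q\setminus S_j|\le\varepsilon_0|Q|$. We stop as soon as there is a dense cube of side $\max\{r_0,\varrho\}$.

Suppose that we have not stopped at $S_j$. Then $\varrho<r_0$. Consider the cubes that are maximal among the dense cubes with side in $[\varrho,r_0]$. They cover $S_j$, and their parents have side at most $r_0$ and are not dense. Let $\widetilde Q_i$ be the maximal ones among these parents. They are disjoint, they cover $S_j$, and each has a dense child $Q_i$. In particular $|S_j|\le(1-\varepsilon_0)\big|\bigcup_i\widetilde Q_i\big|$. Let $Z_i$ be the union of the $k$ copies of $\widetilde Q_i$ that immediately follow it in time, and put $S_{j+1}=\bigcup_iZ_i$.

Fix $x$, and let $(t_1,t_1+d]$ be a component of the section of $S_{j+1}$ at $x$. If the section of $Z_i$ lies in this component, that of $\widetilde Q_i$ lies in $(t_1-d/k,t_1+d]$. By Fubini's theorem $\big|\bigcup_i\widetilde Q_i\big|\le\frac{k+1}{k}|S_{j+1}|$, and so $|S_{j+1}|\ge q|S_j|$.

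The top time increases by at most $(k+1)r_0^2$ at each step. Hence $S_j\subset(0,\frac74]\times[0,1)^m$ for $j\le J$. Since $\varsigma q^J>2$, the process stops at some $j<J$, and Lemma \ref{dense} shows that $C\one_{S_j}$ reaches $Z$.

At each earlier step, Lemma \ref{dense} shows that $Cr_i^{-2}\one_{S_j\cap Q_i}$ reaches $Z_i$, where $r_i$ is the side of $Q_i$. The cubes $Q_i$ are disjoint. So, by Lemma \ref{relay}, if $b\one_{S_{j+1}}$ reaches $Z$ then $Cb\one_{S_j}$ does. After fewer than $J$ steps we arrive at $S_0$.
\end{proof}

The main result of this section allows a different resolution in each direction. We regard subsets of $\R^n$ as subsets of $\{0\}\times\R^n$ when we add them to sets in space-time.

\begin{theorem}\label{boxes}
Let $R=\prod_{i=1}^n[-\ell_i,\ell_i]$ with $\ell_1\ge\dots\ge\ell_n>0$. Let $\ell_*>0$ and $\beta:(0,1]\to(0,1]$. Let $\cF$ be a family of normalized operators on $\R^n$ such that
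\begin{equation}\label{hyp}
\begin{gathered}
\text{whenever $\ell_k<\ell_*$ and $0<\theta\le1$, the projection of each $L\in\cF$}\\
\text{on the variables $(x_k,\dots,x_n)$ belongs to $\cG(\beta(\theta),\theta\ell_k)$.}
\end{gathered}
\end{equation}
For every $\varsigma>0$ there are $\rho>0$ and $C\ge1$, depending only on $n$, $\varsigma$ and the function $\beta$, with the following property. If $Q$ is a cube of side $r\le\rho\ell_*$, and $S\subset Q$ is open with $|S|\ge\varsigma|Q|$, then
$$
Cr^{-2}\one_{S+R}\quad\text{reaches}\quad Q^+ .
$$
\end{theorem}

\begin{proof}
We prove the statement for the last $m$ variables, with the projected family and the projected box $R^m$, by induction on $m$ and for all $\varsigma$ at once.

If $m=0$, then $S$ is an open set of times. Take $\zeta\in C_c^\infty(S)$ with $0\le\zeta\le2/(\varsigma r^2)$ and $\int\zeta=1$. The barrier is $\int_{-\infty}^t\zeta$, cut off after $Q^+$.

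Let $m\ge1$ and $k=n-m+1$, so that the new variable is $x_k$. Let $\rho'$ and $C'$ be the constants for $m-1$ variables and density $\varsigma/2$. Let $\Gamma=\Gamma(m,C')$ be as in Lemma \ref{localize}, and put
$$
\rho=\min\{\rho',(\Gamma+1)^{-1}\},\qquad d=\ell_k/(\Gamma+1).
$$

Consider first a cube $Q_1\subset Q$ of side $\varrho\le d$ with $|S\cap Q_1|\ge\frac\varsigma2|Q_1|$. Some section $S''$ of $S\cap\inte Q_1$ by a hyperplane $\{x_k=\text{const}\}$ has relative measure at least $\varsigma/2$. We apply the induction hypothesis to $S''$, and then Lemma \ref{localize} with $Y=S''+R^{m-1}$. Let $Q_1^*$ be the product of the time interval of $Q_1$ and the closed ball of radius $\Gamma\varrho$ about its spatial corner. Every point of $Q_1^*$ is within $(\Gamma+1)\varrho\le\ell_k$ of the hyperplane. So if its projection lies in $Y$, the point itself lies in $S+R^m$. Therefore
\begin{equation}\label{small}
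8C'\varrho^{-2}\,\one_{(S+R^m)\cap Q_1^*}\quad\text{reaches}\quad Q_1^+ .
\end{equation}
If $r\le d$, we take $Q_1=Q$ and are done.

If $r>d$, then $\ell_k<(\Gamma+1)\rho\ell_*\le\ell_*$, so \eqref{hyp} is available. Divide $Q$ dyadically into cubes of side $\varrho\in(d/4,d/2]$. Let $Q_i$ be those in which $S$ has density at least $\varsigma/2$. Their union has measure at least $\frac\varsigma2|Q|$, and so does $S_1=\bigcup_iQ_i^+$. With $\theta=(64(\Gamma+1))^{-1}$ we have $16\,\theta\ell_k\le\varrho\le r/4$. We may thus apply Lemma \ref{CZ}, rescaled, in the class $\cG(\beta(\theta),\theta\ell_k)$. It shows that $Cr^{-2}\one_{S_1}$ reaches $Q^+$. No point lies in more than $(2\Gamma+2)^m$ of the sets $Q_i^*$. Hence \eqref{small} and Lemma \ref{relay} complete the induction.
\end{proof}

\section{Growth lemma and regularity}\label{regularity}

Assume that the profile varies slowly at $X_0=(0,0)$, with constants $N$ and $\tau_0$. We write $\Theta_s$, $E_s$, $\cC_s$ for the objects at $X_0$. A constant is \emph{universal} if it depends only on $n$, $\lambda$, $\Lambda$ and $N$. For a function $\zeta$ and a compact convex set $\Theta=-\Theta$, put
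$$
\zeta_\Theta(t,x)=\int\zeta(t,x+y)\,U_\Theta(dy).
$$
We begin with a barrier attached to a single rate $s$.

\begin{lemma}\label{onerate}
There are universal $C_1$ and $T_1\ge4$ with the following property. For each $s\ge\tau_0$ with $\cC_s\ne\emptyset$, there is a probability measure $\fp_s$ on the interior of $\cC_s$ such that, if $\zeta\in C_c^\infty(\R^{1+n})$, $0\le\zeta\le1$ and $\int\zeta\,d\fp_s\ge1/4$, then some $\Phi\in C_c^2(\R^{1+n})$ satisfies
\begin{enumerate}
\item $0\le\Phi\le C_1$, and $\Phi\ge1$ in $\cC_{T_1s}$;
\item $\supp\Phi\subset[-\frac1{2s},\infty)\times\frac12E_s$;
\item $M^-\Phi-\Phi_t\ge-C_1s\,\zeta_{\Theta_s/N}$ in $\cC_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $b=N\sqrt n$. By John's theorem, we may choose the coordinates and the unit of time so that
$$
B_1\subset E_s\subset\overline B_{\sqrt n},\qquad2R\subset N^{-1}\Theta_s\subset2nR,\qquad s=(2n\Lambda b^2)^{-1},
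$$
where $R=\prod_i[-\ell_i,\ell_i]$ and $\ell_1\ge\dots\ge\ell_n\ge0$. In particular, $s\le1$ is now a universal number.

For $X\in\cC_s$ and $L=(a,\nu)\in\cL(X)$, let $L'$ be obtained by restricting $\nu$ to $\overline B_b$. Let $\cF$ be the family of all these operators $L'$. Since $E_s(X)\subset\overline B_b$, \eqref{upper} shows that $L'$ is normalized and that $\nu(\{|y|>b\})\le1$. Hence
\begin{equation}\label{kill}
L\Phi\ge L'\Phi-2\Phi\qquad\text{whenever }\Phi\ge0 .
\end{equation}

We check \eqref{hyp}. Convexity gives $U_\Theta\ge\theta^nU_{\theta\Theta}$ for $0<\theta\le1$. Also $\Theta_{s'}(X)\subset\overline B_b$ for $s'\ge s$. Therefore
$$
L'\succeq L_\theta:=\lambda\theta^n\Big(\theta^2A(X),\ \int_s^\infty U_{\theta\Theta_{s'}(X)}\,ds'\Big).
$$
We have $V(L_\theta)=\lambda\theta^{n+2}W$, where $W$ does not depend on $\theta$. By \eqref{john} and \eqref{H}, with the support functions taken at $X$,
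$$
c_ns\big(H_s(\xi)^2-h_s(\xi)^2\big)\le\xi\cdot W\xi\le sb^2|\xi|^2 .
$$
In particular $\tr W\le1$. Put $b'=2n^{3/2}N^2$ and $\ell_*=(2Nb')^{-1}$. The projection of $\Theta_s(X)\subset2nN^2R$ on the variables $(x_k,\dots,x_n)$ lies in the closed ball of radius $b'\ell_k$. Suppose that $\ell_k<\ell_*$ and that $\xi$ is in the span of $e_k,\dots,e_n$. Then $h_s(\xi)\le|\xi|/(2N)$, while $H_s(\xi)\ge|\xi|/N$. So $\xi\cdot W\xi\ge c_1|\xi|^2$, with $c_1\in(0,1]$ universal. The projection of $L_\theta$ has jumps of length at most $\theta b'\ell_k$, and fourth moment at most $(\theta b'\ell_k)^2\lambda\theta^{n+2}$. Thus the projection of $L'$ belongs to
$$
\cG\big(c_1\lambda\theta^{n+2},\ \theta b'c_1^{-1/2}\ell_k\big).
$$
After a change of the parameter $\theta$, this is \eqref{hyp} with a universal function $\beta$. It remains true for the box $R_\epsilon$ in which the vanishing $\ell_i$, if any, are replaced by a small $\epsilon>0$.

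Let $Q$ be the cube of side $r$ for which $Q^+$ is centred at the origin, where $r$ is a small universal number fixed below. Define $\fp_s$ by
$$
\int\zeta\,d\fp_s=\frac1{|Q|}\int_Q\zeta_R .
$$
Since $R\subset\frac12E_s$, this measure is carried by the interior of $\cC_s$ when $r$ is small.

Let $\zeta$ be as in the statement. The open set $S=\{\zeta_R>1/8\}\cap\inte Q$ has $|S|\ge|Q|/8$. On $S+R$ we have $\zeta_{2R}\ge2^{-n-3}$. By uniform continuity, $\zeta_{2R}\ge2^{-n-4}$ on $S+R_\epsilon$ for small $\epsilon$. Moreover $\zeta_{2R}\le n^n\zeta_{\Theta_s/N}$. We apply Theorem \ref{boxes} with $\varsigma=1/8$, and then Lemma \ref{localize} with $x''=x$. This gives $\Phi_0\in C_c^2$ with $0\le\Phi_0\le C$ and
\begin{gather*}
P\Phi_0\ge-Cr^{-2}\zeta_{\Theta_s/N},\qquad\Phi_0\ge1\ \text{ on }Q^+,\\
\supp\Phi_0\subset[-3r^2,2r^2]\times B_{Cr}.
\end{gather*}
Here $C$ is universal and independent of $r$ and $\epsilon$. Fix $r$ so small that (2) holds. By Lemma \ref{geometry}, $\cC_{T_1s}\subset Q^+$ for a universal $T_1$. By \eqref{kill}, the function $\Phi=e^{-2t}\Phi_0$ has all the required properties.
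\end{proof}

Averaging over the rates, we pass from an estimate in measure to a pointwise estimate.

\begin{lemma}[Growth lemma]\label{growth}
Let $T=2T_1$. There is a universal $c_0\in(0,1)$ with the following property. For each $\tau\ge\tau_0$ with $\cC_{T\tau}\ne\emptyset$, there is a probability measure $\fp$ on the interior of $\cC_\tau$ such that, if
\begin{enumerate}
\item $v$ is bounded and non-negative in $(-1/\tau,0]\times\R^n$, and continuous in $\cC_\tau$;
\item $M^-v-v_t\le c_0\tau$ in the viscosity sense at the points of $\cC_\tau$ with $x\in\frac12E_\tau$;
\item $\fp(\{v>1\})\ge1/2$,
\end{enumerate}
then $v\ge c_0$ in $\cC_{T\tau}$.
\end{lemma}

\begin{proof}
Classify the rates $s\in[\tau,2\tau]$ by the dimension of $\Theta_s$ and by the integer part of the logarithm, in base $2$, of its volume in its span. By monotonicity, this divides $[\tau,2\tau]$ into countably many intervals. Let $I_j$ be those of positive length, let $s_j$ be their midpoints, and put
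$$
p_j=|I_j|/\tau,\qquad\fp=\sum_jp_j\,\fp_{s_j}.
$$
Let $X\in\cC_{s_j}$, and let $s$ belong to the left half $I_j'$ of $I_j$. Then $X\in\cC_s$, so $N^{-1}\Theta_{s_j}\subset\Theta_s(X)\subset N\Theta_s$. These three sets have the same span. Comparing volumes, we get
\begin{equation}\label{lastjump}
U_{\Theta_{s_j}/N}\le2N^{2n}\,U_{\Theta_s(X)} .
\end{equation}

Choose a smooth function $0\le\zeta\le1$, compactly supported in the open set $\{v>1\}\cap\inte\cC_\tau$, with $\int\zeta\,d\fp>2/5$. There is a finite set $J$ of indices such that $\sum_{j\in J}p_j\ge1/8$ and $\int\zeta\,d\fp_{s_j}\ge1/4$ for $j\in J$. Let $\Phi_j$ be given by Lemma \ref{onerate}, and put $\Phi=\sum_{j\in J}p_j\Phi_j$. Then $0\le\Phi\le C_1$, and $\Phi\ge1/8$ in $\cC_{T\tau}$. The support of $\Phi$ lies in $[-\frac1{2\tau},\infty)\times\frac12E_\tau$.

Let $X=(t,x)\in\cC_\tau$ be a point with $\zeta(X)=0$. If $X\notin\cC_{s_j}$, then $\Phi_j$ vanishes near $X$, and so $M^-\Phi_j-\partial_t\Phi_j\ge0$ at $X$. For the other indices we integrate \eqref{lastjump} over $I_j'$. As these intervals are disjoint, we obtain
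\begin{equation}\label{sumbarrier}
(M^-\Phi-\Phi_t)(X)\ge-C_2\int\zeta(t,x+y)\,\mu_X(dy),\qquad C_2=8N^{2n}C_1 .
\end{equation}

Put $\varepsilon=\lambda/C_2$ and $c_0=\varepsilon/24$, so that $\varepsilon\Phi\le1/2$. We claim that
\begin{equation}\label{claim}
v\ge\varepsilon\Phi-2c_0(1+\tau t)\qquad\text{in }(-1/\tau,0]\times\R^n .
\end{equation}
This gives $v\ge\varepsilon/8-2c_0=c_0$ in $\cC_{T\tau}$, as required.

If \eqref{claim} fails, the difference of its two sides has a negative minimum $-d$, attained at a point $X=(t,x)\in\supp\Phi$. There $v(X)<1/2$, so $\zeta$ vanishes near $X$. Since $v>1$ on $\supp\zeta$, the function
$$
\phi=\varepsilon\Phi-2c_0(1+\tau t)-d+\tfrac12\zeta
$$
lies below $v$ and touches it at $X$. We have $\frac12M^-\zeta(X)\ge\lambda\int\zeta(t,x+y)\,\mu_X(dy)$. With \eqref{sumbarrier}, this gives $(M^-\phi-\phi_t)(X)\ge2c_0\tau$, which contradicts (2).
\end{proof}

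We can now prove the main theorem.

\begin{theorem}[H\"older estimate]\label{holder}
Suppose that the profile varies slowly at $X_0=(0,0)$, with constants $N$ and $\tau_0$. Let $u$ be bounded in $(-1/\tau_0,0]\times\R^n$ and continuous in $\cC_{\tau_0}$, and suppose that
$$
M^-u-u_t\le C_0\qquad\text{and}\qquad M^+u-u_t\ge-C_0\qquad\text{in }\cC_{\tau_0}
$$
in the viscosity sense. Then, for every $\tau\ge\tau_0$ with $\cC_\tau\ne\emptyset$,
$$
\osc_{\cC_\tau}u\le C\Big(\frac{\tau_0}{\tau}\Big)^{\gamma}\Big(\sup|u|+\frac{C_0}{\tau_0}\Big),
$$
where $\gamma\in(0,1)$ and $C$ depend only on $n$, $\lambda$, $\Lambda$ and $N$.
\end{theorem}

\begin{proof}
After changing the unit of time and dividing $u$ by a constant, we may assume that $\tau_0=1$, $|u|\le1/2$ and $C_0\le c_0/8$. Put $\tau_k=T^k$ and $\omega_k=(1-\varepsilon)^k$, with $\varepsilon\in(0,c_0/4]$ universal and fixed below. As long as $\cC_{\tau_k}\ne\emptyset$, we construct decreasing intervals $[\underline u_k,\overline u_k]$ of length $\omega_k$ that contain $u(\cC_{\tau_k})$, starting from $[-\frac12,\frac12]$. This proves the theorem, with $T^{-\gamma}=1-\varepsilon$.

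Suppose that the intervals have been found up to the index $k$, and that $\cC_{\tau_{k+1}}\neq\emptyset$. For $1\le j\le k$, choose $\chi_j\in C_c^\infty(\inte E_{\tau_j})$ with $0\le\chi_j\le1$ and $\chi_j=1$ on $\frac34E_{\tau_j}$. Put
$$
g=\sum_{j=1}^k\varepsilon\,\omega_{j-1}(1-\chi_j),\qquad v_1=\frac{4(u-\underline u_k+g)}{\omega_k},\qquad v_2=\frac{4(\overline u_k-u+g)}{\omega_k}.
$$
At step $j$ each endpoint moves by at most $\varepsilon\omega_{j-1}$. Hence $v_1,v_2\ge0$ in $(-1/\tau_k,0]\times\R^n$.

Let $X\in\cC_{\tau_k}$ with $x\in\frac12E_{\tau_k}$, and let $(a,\nu)\in\cL(X)$. In coordinates where $B_1\subset E_{\tau_j}\subset\overline B_{\sqrt n}$, the bound \eqref{upper} gives $\nu(\R^n\setminus\frac14E_{\tau_j})\le C\tau_j$. Since $T(1-\varepsilon)\ge2$, it follows that
$$
M^+g(X)\le C\varepsilon\sum_{j=1}^k\omega_{j-1}\tau_j\le C'\varepsilon\,\omega_k\tau_k .
$$
Also $\omega_k\tau_k\ge1$. If $C'\varepsilon\le c_0/8$, both $v_1$ and $v_2$ therefore satisfy hypothesis (2) of Lemma \ref{growth} with $\tau=\tau_k$. As $v_1+v_2\ge4$, one of them satisfies (3), and is then at least $c_0$ in $\cC_{\tau_{k+1}}$. In that cylinder $g=0$. So we can raise $\underline u_k$, or lower $\overline u_k$, by $\varepsilon\omega_k\le c_0\omega_k/4$.
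\end{proof}

\begin{remark}\label{optimal}
The sets $E_\tau$ are optimal, up to a constant factor in $\tau$. Let the profile be independent of $X$, and let $\bar x\notin E_\tau$. There is $\xi$ with $\xi\cdot\bar x=\pi$ and $H_\tau(\xi)<\pi$. Then $L_0\cos(\xi\cdot x)=-\kappa\cos(\xi\cdot x)$, where $\kappa\le4\pi^2\Psi_{L_0}(\xi/\pi)\le8\pi^2\tau$ by \eqref{symbol}. The solution $e^{-\kappa t}\cos(\xi\cdot x)$ of $u_t=L_0u$ is bounded by an absolute constant for $-1/\tau<t\le0$. Yet its values at $(0,0)$ and $(0,\bar x)$ differ by $2$.
\end{remark}

\begin{corollary}[Liouville theorem]
Let the profile be independent of $X$, and let some $E_\tau$ have interior points. If $u$ is bounded and continuous in $(-\infty,0]\times\R^n$, and $M^-u\le u_t\le M^+u$ there in the viscosity sense, then $u$ is constant.
\end{corollary}

\begin{proof}
By Lemma \ref{geometry}, the cylinders $\cC_\tau$ exhaust $(-\infty,0]\times\R^n$ as $\tau\to0$. Fix $\tau$ and let $\tau_0\to0$ in Theorem \ref{holder}.
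\end{proof}

Next we return to the kernels \eqref{CLUkernel}, and let the exponents depend on $x$. Put
$$
b_i=n+\sigma_i,\qquad q=\sum_i\frac1{b_i},\qquad c_\sigma=q-1+\frac{2}{\max_ib_i}.
$$
This is the normalization of \cite{CLU}.

\begin{corollary}\label{variable}
Let $\sigma_i:\R^n\to[\sigma_0,2)$, with $\sigma_0>0$. Suppose that for all $x\ne z$,
$$
|\sigma_i(x)-\sigma_i(z)|\le\frac{H}{\log(e+|x-z|^{-1})},\qquad c_{\sigma(x)}\le Hc_{\sigma(z)} .
$$
Let $u$ be a bounded viscosity solution of $\inf_\alpha\sup_\beta L_{\alpha\beta}u=f$ in $B_1$, where the kernels at $x$ satisfy \eqref{bounds} with $K$ given by \eqref{CLUkernel} for $\sigma=\sigma(x)$. Then
$$
\|u\|_{C^{\gamma'}(B_{1/2})}\le C\big(\sup|u|+\sup|f|\big),
$$
where $\gamma'>0$ and $C$ depend only on $n$, $\lambda$, $\Lambda$, $\sigma_0$ and $H$.
\end{corollary}

\begin{proof}
We write $\approx$ for equality up to factors depending only on $n$ and $\sigma_0$. Put $\alpha_i=b_i(1-q)\ge\sigma_0/3$ and $\bar b=\max_ib_i$. We have
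$$
c_\sigma=\frac{2-\max_j\sigma_j}{\bar b}+\sum_j\Big(\frac1{b_j}-\frac1{\bar b}\Big),\qquad\frac{2-\alpha_i}{b_i}=c_\sigma+2\Big(\frac1{b_i}-\frac1{\bar b}\Big).
$$
Hence $2-\alpha_i\approx c_\sigma>0$, and consequently $c_\sigma^{1/\alpha_i}\approx c_\sigma^{1/2}$.

The level set $\{\sum_i|y_i|^{b_i}\le r\}$ is convex, and has volume $\approx r^q$. It equals $\Theta_\tau$ for some $\tau\approx c_\sigma r^{q-1}$. So $\Theta_\tau$ is comparable to the box with half-sides $c_\sigma^{1/2}\tau^{-1/\alpha_i}$. By \eqref{H}, $E_\tau$ is comparable to the box with half-sides $\tau^{-1/\alpha_i}$.

If $\tau\ge1$ and $x\in x_0+E_\tau(x_0)$, then $|x-x_0|\le C\tau^{-1/2}$. This gives $|\alpha_i(x)^{-1}-\alpha_i(x_0)^{-1}|\log\tau\le C$, so the profile varies slowly. We apply Theorem \ref{holder} at each $x_0\in B_{1/2}$, with $\tau_0$ so large that $E_{\tau_0}(x_0)\subset B_{1/2}$. Since $E_\tau(x_0)$ contains a ball of radius $c\tau^{-3/\sigma_0}$, the estimate follows with $\gamma'=\gamma\sigma_0/3$.
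\end{proof}

\begin{remark}
Here are three more cases of Theorem \ref{holder}.
\begin{enumerate}
\item For $K=|y|^{-n}\one_{B_1}$, the set $E_\tau$ is a ball of radius comparable to $e^{-c\tau}$. We recover a modulus of continuity $|\log r|^{-\gamma}$, as in \cite{KM}.
\item For $K=(2-\sigma)\min\{|y|^{-n-\sigma},\rho^{-n-\sigma}\}$, the sets $E_\tau$ are balls that shrink to $\overline B_\rho$ as $\tau$ increases to $\int K$. We obtain an estimate down to the truncation scale, with constants independent of both $\rho$ and $\sigma$. For even kernels comparable to $K$, this is a robust estimate of the kind asked for in \cite{KSS}.
\item Let $x=(x',x'')$ with $x''\in\R^k$. Take $A$ to be the projection on the variables $x'$, and $\Theta_s$ to be balls in the variables $x''$. This covers
$$
\tr\big(a(X)D^2_{x'}u\big)+\int_{\R^k}\delta\big(u,x,(0,y'')\big)\frac{(2-\sigma)\,b(X,y'')}{|y''|^{k+\sigma}}\,dy'',
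$$
where $\lambda I\le a\le\Lambda I$, and $\lambda\le b\le\Lambda$ is even in $y''$. The coefficients are only measurable, the diffusion is degenerate, and the jump measure is singular.
\end{enumerate}
\end{remark}

We end with an a priori estimate for translation invariant equations in the whole space.

\begin{theorem}[$C^{1,\gamma}$ estimates]
Let the profile and the operators $L_{\alpha\beta}\in\cL$ be independent of $X$, and let every $E_\tau$ have interior points. Let $u$ be a bounded classical solution of $u_t=\inf_\alpha\sup_\beta L_{\alpha\beta}u$ in $(-1,0]\times\R^n$. Then, for all $x\in\R^n$ and $\tau\ge4$,
$$
|u_t(0,x)|+\tau^{\gamma}\osc_{\cC_\tau(0,x)}u_t\le C\sup|u|,
$$
where $\gamma>0$ and $C$ depend only on $n$, $\lambda$ and $\Lambda$. If in addition $E_\tau\supset B_{\tau^{-1/\sigma_0}}$ for all $\tau\ge1$, then $\|u(0,\cdot)\|_{C^{1,\gamma'}(\R^n)}\le C'\sup|u|$, where $\gamma'>0$ and $C'$ depend also on $\sigma_0$.
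\end{theorem}

\begin{proof}
We use incremental quotients, as in \cite[\S5.3]{CC}. Assume that $|u|\le1$, and decrease $\gamma$ so that $1/\gamma$ is not an integer. Put $\Delta_hu(t,x)=u(t,x)-u(t-h,x)$. The function $w=\Delta_hu$ satisfies $M^-w\le w_t\le M^+w$.

Suppose that $|\Delta_hu|\le Ch^\kappa$ for all small $h$ on a slab $(t_1,0]\times\R^n$; this is true for $\kappa=0$. Theorem \ref{holder}, applied to $\Delta_hu$, gives $|\Delta_h\Delta_hu|\le Ch^{\kappa+\gamma}$ on a slightly smaller slab. We have $2\Delta_hu=\Delta_{2h}u+\Delta_h\Delta_hu$. Summing over the dyadic multiples of $h$, we get $|\Delta_hu|\le Ch^{\min\{1,\kappa+\gamma\}}$ on a slab that is again slightly smaller. After at most $1/\gamma+1$ steps we find $|\Delta_hu|\le Ch$ for $t>-1/2$. One more application of Theorem \ref{holder}, to $\Delta_hu/h$, proves the first estimate.

Under the additional hypothesis, Theorem \ref{holder} is a H\"older estimate in $x$ with exponent $\gamma\sigma_0$. The same argument then applies to increments in $x$.
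\end{proof}

\begin{thebibliography}{99}

\bibitem{ABP} \'A. Arroyo, P. Blanc and M. Parviainen, Local regularity estimates for general discrete dynamic programming equations, \textit{J. Math. Pures Appl.} \textbf{167} (2022), 225--256.

\bibitem{BL} R.F. Bass and D.A. Levin, Harnack inequalities for jump processes, \textit{Potential Anal.} \textbf{17} (2002), 375--388.

\bibitem{CC} L.A. Caffarelli and X. Cabr\'e, \textit{Fully nonlinear elliptic equations}, Amer. Math. Soc. Colloq. Publ. \textbf{43}, Providence, 1995.

\bibitem{CLU} L.A. Caffarelli, R. Leit\~ao and J.M. Urbano, Regularity for anisotropic fully nonlinear integro-differential equations, \textit{Math. Ann.} \textbf{360} (2014), 681--714.

\bibitem{CS} L.A. Caffarelli and L. Silvestre, Regularity theory for fully nonlinear integro-differential equations, \textit{Comm. Pure Appl. Math.} \textbf{62} (2009), 597--638.

\bibitem{CTU} L.A. Caffarelli, R. Teymurazyan and J.M. Urbano, Fully nonlinear integro-differential equations with deforming kernels, \textit{Comm. Partial Differential Equations} \textbf{45} (2020), 847--871.

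\bibitem{CD} H. Chang-Lara and G. D\'avila, Regularity for solutions of non local parabolic equations, \textit{Calc. Var. Partial Differential Equations} \textbf{49} (2014), 139--172.

\bibitem{CM} Z.-Q. Chen and X. Meng, Harnack inequalities and H\"older regularities for non-local operators with diffusive components, arXiv:2612.12972.

\bibitem{dSL} E.B. dos Santos and R. Leit\~ao, On the H\"older regularity for solutions of integro-differential equations like the anisotropic fractional Laplacian, arXiv:1908.00525.

\bibitem{E} L.C. Evans, Some estimates for nondivergence structure, second order elliptic equations, \textit{Trans. Amer. Math. Soc.} \textbf{287} (1985), 701--712.

\bibitem{FS} E.B. Fabes and D.W. Stroock, The $L^p$-integrability of Green's functions and fundamental solutions for elliptic and parabolic equations, \textit{Duke Math. J.} \textbf{51} (1984), 997--1016.

\bibitem{G} T. Grzywny, On Harnack inequality and H\"older regularity for isotropic unimodal L\'evy processes, \textit{Potential Anal.} \textbf{41} (2014), 1--29.

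\bibitem{IS} C. Imbert and L. Silvestre, An introduction to fully nonlinear parabolic equations, in \textit{Lecture Notes in Math.} \textbf{2086}, Springer, 2013, 7--88.

\bibitem{JX} Y. Jiang and L. Xu, A counterexample to integral Aleksandrov--Bakelman--Pucci estimates for a nonlocal operator, arXiv:2610.16162.

\bibitem{KM} M. Kassmann and A. Mimica, Intrinsic scaling properties for nonlocal operators, \textit{J. Eur. Math. Soc.} \textbf{19} (2017), 983--1011.

\bibitem{KL} M. Kim and K.-A. Lee, Regularity for fully nonlinear integro-differential operators with kernels of variable orders, arXiv:1805.07955.

\bibitem{KSS} M. Kim, L. Schleef and R.W. Schwab, Partial H\"older regularity for fully nonlinear nonlocal parabolic equations with integrable kernels, arXiv:2601.15096.

\bibitem{KKL} S. Kim, Y.-C. Kim and K.-A. Lee, Regularity for fully nonlinear integro-differential operators with regularly varying kernels, \textit{Potential Anal.} \textbf{44} (2016), 673--705.

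\bibitem{Ki} S. Kitano, Harnack inequalities and H\"older estimates for fully nonlinear integro-differential equations with weak scaling conditions, arXiv:2207.02617.

\bibitem{Kr} N.V. Krylov, \textit{Controlled diffusion processes}, Springer, New York, 1980.

\bibitem{KS} N.V. Krylov and M.V. Safonov, A certain property of solutions of parabolic equations with measurable coefficients, \textit{Izv. Akad. Nauk SSSR Ser. Mat.} \textbf{44} (1980), 161--175.

\bibitem{KT} H.-J. Kuo and N.S. Trudinger, Linear elliptic difference inequalities with random coefficients, \textit{Math. Comp.} \textbf{55} (1990), 37--53.

\bibitem{MM} J. Malmquist and M. Murugan, Counterexamples to elliptic Harnack inequality for isotropic unimodal L\'evy processes, arXiv:2209.09778.

\bibitem{Mou} C. Mou, Existence of $C^\alpha$ solutions to integro-PDEs, \textit{Calc. Var. Partial Differential Equations} \textbf{58} (2019), Paper No. 143.

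\bibitem{SS} R.W. Schwab and L. Silvestre, Regularity for parabolic integro-differential equations with very irregular kernels, \textit{Anal. PDE} \textbf{9} (2016), 727--772.

\bibitem{S} L. Silvestre, H\"older estimates for solutions of integro-differential equations like the fractional Laplace, \textit{Indiana Univ. Math. J.} \textbf{55} (2006), 1155--1174.

\end{thebibliography}

\end{document}
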